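\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,esint}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Codimension four regularity under a Kato bound]{Codimension four regularity under a Kato bound on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the codimension four theorem of Cheeger and Naber remains true if the Ricci tensor is only controlled in the Kato class.
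Non-collapsed limits are then continuous Riemannian manifolds away from a closed set of codimension at least four, and in dimension four only finitely many diffeomorphism types occur.
The same conclusions follow from lower bounds on the $Q$-curvature and the scalar curvature, together with an integral bound on the latter.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to establish the following regularity estimate:

\begin{Theorem} \label{Thm:main}
Given $n \geq 3$, $v > 0$ and $0 < q < 4$, one can find constants $\delta = \delta(n,v,q) > 0$ and $C = C(n,v,q) < \infty$ with the following property:

Let $(M^n,g)$ be a closed Riemannian manifold with heat kernel $K$, and set
\[ \kappa(t) := \sup_{x \in M} \int_0^t \int_M K(x,y,s) \, |{\Ric}|(y) \, dg(y) \, ds. \]
Suppose that $\kappa(1) \leq \delta$ and that $|B(o,1)| \geq v$ for some $o \in M$.

Then the harmonic radius $\rho$ satisfies
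\[ \big| \{ x \in B(o,1) \; : \; \rho(x) < r \} \big| \leq C r^q \qquad \text{for all } r > 0. \]
If $n = 3$, then $\rho \geq C^{-1}$ on $B(o,1)$.
\end{Theorem}

Here $|\cdot|$ denotes volume, and $\rho(x)$ is the supremum of all $r$ for which there is a harmonic embedding $z : B(x,r) \to \IR^n$ whose Gram matrix $G^{ab} = \langle \nabla z^a, \nabla z^b \rangle$ satisfies $|G - I| \leq \eta$.
The constant $\eta = \eta(n) > 0$ is fixed in Section \ref{sec:regular}.
The function $\rho$ is positive and $1$-Lipschitz.

For bounded Ricci curvature, Theorem \ref{Thm:main} is due to Cheeger and Naber \cite{CN15}, and Jiang and Naber \cite{JN21} reached the endpoint $q = 4$, which we do not treat.
The result of \cite{CN15} has been extended to Ricci curvature in $L^p$, $p > n/2$ (see \cite{Qia23}, and \cite{TZ16} for the K\"ahler case), to bounded Bakry--\'Emery curvature \cite{ZZ19} and to Ricci flows with bounded scalar curvature \cite{Bam18}.
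A version for non-negative Ricci curvature that is small in $L^1$ appears in \cite{RP26}.
The Kato condition is the scale-invariant condition under which the heat kernel estimates behind this theory are known to persist \cite{Car19, Ros19}.
Limits under a Kato bound on the negative part of $\Ric$ were studied by Carron, Mondello and Tewodrose \cite{CMT24, CMT22, CMT23}.
Under an additional Dini condition they obtained a H\"older manifold away from a set of codimension two.
To our knowledge, it was open whether a two-sided Kato bound improves this to codimension four.

The hypothesis of Theorem \ref{Thm:main} does not bound $\Ric$ in $L^p$ for any $p > 1$, because it allows the curvature to concentrate along a hypersurface.
It implies that $r^{2-n} \int_{B(x,r)} |{\Ric}|$ is small for all $x$ and $r \leq 1$, but it cannot be replaced by this weaker condition.
To see this, smooth out a surface with a cone point of small angle deficit and take the product with a flat torus.
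The Kummer construction shows that the codimension cannot exceed four.

For limit spaces, Theorem \ref{Thm:main} gives:

\begin{Corollary} \label{Cor:limits}
Let $(M^n_i, g_i, o_i)$ be pointed closed manifolds such that
\begin{equation} \label{eq:Katoseq}
 \inf_i |B(o_i,1)| > 0 \qquad \text{and} \qquad f(t) := \sup_i \kappa_i(t) \longrightarrow 0 \quad \text{as } t \to 0.
\end{equation}
Then a subsequence converges in the pointed Gromov--Hausdorff sense to a space $X = \RR \sqcup \Sing$.
The set $\Sing$ is closed, its bounded subsets have Minkowski dimension at most $n-4$, and it is empty if $n = 3$.
The set $\RR$ is a $C^1$-manifold with a continuous Riemannian metric $g_\infty$, and on $\RR$ the convergence holds in the $C^0$ Cheeger--Gromov sense.
If $f(t) = O(t^{\alpha/2})$ for some $0 < \alpha < 1$, then $g_\infty$ is locally $C^{0,\alpha}$.
\end{Corollary}

No rate of decay of $f$ is needed here.
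In general $g_\infty$ is not H\"older continuous, as the conformal factor $\exp(1/\log\log |x|^{-1})$ near $0 \in \IR^n$ shows.

The finiteness theorem of \cite{CN15} carries over as well.

\begin{Corollary} \label{Cor:finite}
Let $n \in \{3,4\}$, let $v, D > 0$ and let $f$ be a function with $f(t) \to 0$ as $t \to 0$.
Then the closed $n$-manifolds with $\kappa \leq f$, volume at least $v$ and diameter at most $D$ represent finitely many diffeomorphism types.
\end{Corollary}

Our last consequence involves no assumption on the Ricci tensor.
It concerns the scalar curvature $R$ and Branson's $Q$-curvature
\[ Q = - \frac{\Delta R}{2(n-1)} - \frac{2 |{\Ric}|^2}{(n-2)^2} + \frac{n^3 - 4n^2 + 16n - 16}{8(n-1)^2(n-2)^2} R^2. \]

\begin{Corollary} \label{Cor:Q}
Given $n \geq 3$, $\Lambda > 0$, $p > \frac{n}2$ and $0 < \alpha < 1 - \frac{n}{2p}$, one can find $C < \infty$ with the following property:

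Let $(M^n,g)$ be closed and suppose that for all $x \in M$ and $0 < r \leq 1$
\[ Q \geq -\Lambda, \qquad R \geq - \Lambda, \qquad \int_{B(x,1)} |R|^p \leq \Lambda, \qquad |B(x,r)| \geq \Lambda^{-1} r^n. \]
Then $\kappa(t) \leq C t^{\alpha/2}$ for $t \leq 1$.
So Corollaries \ref{Cor:limits} and \ref{Cor:finite} apply, and limits of such manifolds are $C^{0,\alpha}$ Riemannian manifolds away from a closed set of codimension at least four.
\end{Corollary}

For bounded scalar curvature, the passage from $Q$ to a Kato bound is known (see \cite{Car19, CR21}).
It is an elliptic counterpart of an estimate of Bamler and Zhang for Ricci flows \cite[Section 3]{BZ19}.

Our proof follows the plan of \cite{CN15}: codimension two is excluded by blowing up along a level set of a harmonic map, and codimension three by a cobordism argument.
Three ingredients have to be replaced.
Instead of volume comparison, we use an almost monotonicity of the Nash entropy whose error does not accumulate over scales (Lemma \ref{Lem:entropy}).
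Instead of the transformation theorem of \cite{CN15}, we use a direct iteration that only involves the top-degree Jacobian (Lemma \ref{Lem:step}).
Instead of $W^{2,p}$-estimates, we use the maximum principle (Lemma \ref{Lem:osc}).

From now on $n \geq 3$ is fixed and all manifolds $M$ are closed and connected.
Unless other dependencies are indicated, $C$ and $c$ denote positive constants that depend only on $n$.

\section{Heat kernel and volume bounds} \label{sec:volume}
We write $P_t = e^{t\Delta}$.
The function $\kappa$ is continuous and subadditive, and rescaling $g$ to $r^{-2} g$ turns it into $t \mapsto \kappa(r^2 t)$.

Let us recall what is known if $\kappa(T) \leq \frac1{16n}$ (see \cite{Car19}, \cite[Section 2]{CMT22}, \cite{CMT23}).
Balls of radius $r \leq \sqrt{T}$ satisfy the doubling and Poincar\'e inequalities with dimensional constants.
For $t < T$ we have
\begin{equation} \label{eq:Gauss}
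 \frac{c \, e^{-C d^2(x,y)/t}}{|B(x,\sqrt{t})|} \leq K(x,y,t), \qquad \Big( K + t \frac{|\nabla_y K|^2}{K} \Big)(x,y,t) \leq \frac{C e^{-d^2(x,y)/5t}}{|B(x,\sqrt{t})|},
\end{equation}
where the gradient bound comes from the Li--Yau inequality and the Gaussian bound for $\partial_t K$.
For $r < \sqrt{T}$ there are cutoff functions $\chi$ that equal $1$ on $B(x,r/2)$, vanish outside $B(x,r)$ and satisfy $|\Delta \chi| \leq C r^{-2}$.
Finally, by \cite[Theorem A]{CMT23} there is a function $0 \leq h \leq 4 \kappa(T)$ such that
\begin{equation} \label{eq:timechange}
 (M, e^{2h} g, e^{2h} dg) \quad \text{is an} \quad \RCD \big( {-4\kappa(T)/T}, \; n + 4(n-2)^2 \kappa(T) \big) \text{ space}.
\end{equation}
This weighted manifold has the same harmonic functions as $(M,g)$, so these satisfy the Cheng--Yau gradient estimate.

By subadditivity we can fix $\delta_0 = \delta_0(n) > 0$ so small that $\kappa(T) \leq \delta_0$ makes these facts available at each of the dimensional multiples of the scale $\sqrt{T}$ that occur below.
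The lower bound in (\ref{eq:Gauss}) shows that
\begin{equation} \label{eq:Morrey}
 r^2 \fint_{B(x,r)} |{\Ric}| \leq C \kappa(r^2) \qquad \text{if } \kappa(r^2) \leq \delta_0.
\end{equation}

We first show that non-collapsing propagates to all smaller scales.
For this we use the Nash entropy
\[ \NN_x(t) := - \int_M K(x,y,t) \log K(x,y,t) \, dg(y) - \frac{n}2 \log (4\pi e t). \]

\begin{Lemma} \label{Lem:entropy}
If $\kappa(T) \leq \delta_0$, then for all $x \in M$ and $0 < s \leq t \leq T$
\begin{equation} \label{eq:almostmono}
 \NN_x(t) \leq \NN_x(s) + C \kappa(T), \qquad \NN_x(t) \leq C \kappa(T).
\end{equation}
Moreover, for $0 < r \leq \sqrt{T}$
\begin{equation} \label{eq:Ahlfors}
 c \, T^{-n/2} |B(x,\sqrt{T})| \leq r^{-n} |B(x,r)| \leq C.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\WW(t) := \frac{d}{dt} (t \NN_x(t))$ and $K = K(x, \cdot, t)$.
Ni's formula \cite{Ni04} reads
\[ \WW'(t) = -2t \int_M \Big( \Big| \nabla^2 \log K + \frac{g}{2t} \Big|^2 + \Ric (\nabla \log K, \nabla \log K) \Big) K \, dg. \]
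As in \cite[Lemma 3.2]{BZ19}, we combine the upper and lower bounds in (\ref{eq:Gauss}) to compare with the kernel at a later time.
This gives $t |\nabla K|^2 / K \leq C K(x, \cdot, Lt)$ for some $L = L(n)$, and hence $\WW'(t) \leq C P_{Lt} |{\Ric}| (x)$.
So $\WW(t) \leq \WW(s) + C \kappa(T)$ for $s \leq t \leq T$.
Since $\NN_x(0+) = 0$ and $\NN_x(t) = \int_0^1 \WW(at) \, da$, we obtain (\ref{eq:almostmono}).

By (\ref{eq:Gauss}) we have $-\log K = \log |B(x,\sqrt{t})| + O(1 + d^2(x,\cdot)/t)$, and doubling gives $\int d^2(x,\cdot) K \leq Ct$.
So $|\NN_x(r^2) - \log (r^{-n} |B(x,r)|)| \leq C$, and (\ref{eq:Ahlfors}) follows from (\ref{eq:almostmono}).
\end{proof}

The next lemma lets us treat $|{\Ric}|$ as an error term in elliptic inequalities.

\begin{Lemma} \label{Lem:elliptic}
Suppose that $\kappa(r^2) \leq \delta_0$ and $B(x,2r) \neq M$.
Then the Dirichlet Green operator $\GG$ of $B := B(x,r)$ satisfies
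\[ \GG 1 \leq C r^2 \qquad \text{and} \qquad \GG |{\Ric}| \leq C \kappa(r^2). \]
If $\Delta w \geq - a |{\Ric}|$ on $B$ for some constant $a \geq 0$, then
\begin{equation} \label{eq:meanvalue}
 \sup_{B(x,r/2)} w \leq C \fint_B w_+ + C a \kappa(r^2).
\end{equation}
If in addition $w \leq 0$, then
\begin{equation} \label{eq:weakHarnack}
 \fint_{B(x,r/2)} |w| \leq C \inf_{B(x,r/2)} |w| + C a \kappa(r^2).
\end{equation}
\end{Lemma}

\begin{proof}
Pick $y$ with $d(x,y) = 2r$.
Integrating the lower bound in (\ref{eq:Gauss}) over $B(y,r)$ gives $P_{r^2} 1_B \leq 1 - c$ on $B$.
So the Dirichlet semigroup $P^B_t \leq P_t$ satisfies $P^B_{jr^2} 1 \leq (1-c)^j$.
The first two bounds now follow from $\GG = \sum_{j \geq 0} P^B_{jr^2} \int_0^{r^2} P^B_s \, ds$.
The other two are Moser's mean value and weak Harnack inequalities (see \cite{SC02}), applied to the subharmonic function $w - a \GG |{\Ric}|$.
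\end{proof}

We end this section with the facts on limit spaces that we will use.
A sequence $(M_i,g_i,o_i)$ that satisfies (\ref{eq:Katoseq}) will be called a \emph{Kato sequence}.
After passing to a subsequence it converges, with its Riemannian measures, to a pointed metric measure space $(X,d,\mm,o)$, and the harmonic radii converge to a function $\rho_\infty : X \to [0,\infty]$.
We pass to such subsequences without comment, and we set
\[ \RR := \{ \rho_\infty > 0 \}, \qquad \Sing := \{ \rho_\infty = 0 \}. \]
The heat kernels converge to that of $X$ by \cite[Section 2]{CMT22}.
Because of (\ref{eq:Gauss}), it follows that $\NN_{x_i}(t) \to \NN_x(t)$ whenever $x_i \to x$ and $\kappa_i(t) \leq \delta_0$ for large $i$.

A \emph{null sequence} is a Kato sequence such that $\kappa_i(1) \to 0$ and such that $\liminf_i |B(o_i,r)| \geq v r^n$ for some $v > 0$ and all $r > 0$.
In this case $\kappa_i(T) \to 0$ for every $T$.
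By (\ref{eq:Ahlfors}), blowing up a Kato sequence at scales $r_i \to 0$, around points at bounded distance from $o_i$, produces a null sequence.
By (\ref{eq:timechange}), the limit $X$ of a null sequence is an $\RCD(0,n)$ space, and the following results apply.

\begin{enumerate}[label=(\Alph*)]
\item \label{it:cones} We have $v r^n \leq \mm(B(x,r)) \leq C r^n$, so $\mm$ is a constant multiple of $\mathcal{H}^n$ \cite{BGHZ23}.
If $r^{-n} \mm(B(x,r))$ is constant, then $X$ is a metric cone with vertex $x$.
In particular all tangent cones, including those at infinity, are metric cones \cite{DG16}.
The set of points at which no tangent cone splits off $\IR^{k+1}$ has Hausdorff dimension at most $k$ \cite{DG18}.
\item \label{it:harmonic} Locally uniform limits of harmonic functions on balls in $M_i$ are harmonic, and the inner products of their gradients converge strongly in $L^1_{\mathrm{loc}}$.
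On any ball, every harmonic function on $X$ is such a limit \cite{AH18}.
\item \label{it:split} If $u : X \to \IR^k$ is harmonic and $\langle \nabla u^a, \nabla u^b \rangle = \delta^{ab}$, then $X = \IR^k \times Y$ as a metric measure space and $u$ is the projection.
This is a form of Gigli's splitting theorem, see \cite[Lemma 1.21]{ABS19}.
\end{enumerate}

\section{Level sets of splitting maps}
For a harmonic map $u = (u^1, \ldots, u^k)$, $1 \leq k \leq n$, we set
\[ G^{ab} := \langle \nabla u^a, \nabla u^b \rangle, \qquad \Omega := du^1 \wedge \ldots \wedge du^k, \qquad J := |\Omega| = \sqrt{\det G}. \]
Bochner's formula states that
\begin{equation} \label{eq:Bochner}
 \Delta G^{ab} = 2 \langle \nabla^2 u^a, \nabla^2 u^b \rangle + 2 \Ric (\nabla u^a, \nabla u^b).
\end{equation}
By Kato's inequality $\Delta J \geq - |\nabla^* \nabla \Omega|$ in the sense of distributions.
So $\Delta J$ is a signed Radon measure, and we denote its positive part by $\mu_u$.
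For $A \in GL(k)$ we have $\mu_{Au} = |{\det A}| \, \mu_u$.

We call $u$ an \emph{$\eps$-splitting} on a ball $B$ if
\[ G \leq I \quad \text{on } B \qquad \text{and} \qquad \fint_B \tr (I - G) \leq \eps. \]
Note that $G \leq I$ implies $0 \leq 1 - J \leq \tr(I-G)$ and $G \geq J^2 I$.

The following lemma shows that the splitting property passes to a smaller scale with no loss in $\eps$, as long as $\mu_u$ is small.

\begin{Lemma} \label{Lem:step}
There are dimensional constants $\eps_1, c_1, \theta_1 > 0$ with the following property:

Let $0 < \eps \leq \eps_1$ and let $u$ be an $\eps$-splitting on $B(x,r)$, where $B(x,2r) \neq M$.
Suppose that $\kappa(r^2) \leq c_1 \eps$ and
\begin{equation} \label{eq:musmall}
 r^2 \mu_u (B(x,r)) \leq c_1 \eps |B(x,r)|.
\end{equation}
Then there are a radius $s \in [\theta_1 r, r/8]$ and a matrix $A \in GL(k)$ with $\|A\| \leq 2$ such that $Au$ is an $\eps$-splitting on $B(x,s)$.
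\end{Lemma}

\begin{proof}
Rescale so that $r = 1$ and write $B_s := B(x,s)$.
Let $\theta_1 := 8^{-N}$, where the integer $N$ will be chosen at the end.
The constants $C$ below depend on neither $N$ nor $c_1$.

Let $\GG$ be the Green operator of $B_1$.
The function $1 - J - \GG \mu_u$ is subharmonic and at most $1 - J$.
So by (\ref{eq:meanvalue}) it is at most $C\eps$ on $B_{1/2}$.
Moreover,
\[ \int_{B_1} \GG \mu_u = \int_{B_1} \GG 1 \, d\mu_u \leq C c_1 \eps |B_1|. \]
If $c_1$ is small depending on $N$, then by doubling the right-hand side is less than $\eps |B_{\theta_1}|$.
Hence there is a point in $B_{\theta_1}$ at which $1 - J \leq C \eps$, and therefore $G \geq (1 - C\eps) I$.

Let $E \subset \IR^k$ consist of the unit vectors $e_a$ and $(e_a + e_b)/\sqrt2$, $a < b$.
For $\xi \in E$ consider the non-decreasing function $m_\xi(s) := \sup_{B_s} G(\xi,\xi)$.
We have just shown that
\[ 1 - C\eps \leq m_\xi(\theta_1) \leq m_\xi(1) \leq 1. \]
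By the pigeonhole principle, applied to $\sum_\xi m_\xi$, there is an $s \in \{ 8^{-1}, \ldots, 8^{-N} \}$ with $m_\xi(8s) - m_\xi(s) \leq C \eps / N$ for all $\xi \in E$.

Let $\overline{G}$ be the constant symmetric matrix with $\overline{G}(\xi,\xi) = m_\xi(8s)$ for $\xi \in E$, so that $|\overline{G} - I| \leq C\eps$.
By (\ref{eq:Bochner}) we have $\Delta G(\xi,\xi) \geq -2 |{\Ric}|$ for every unit vector $\xi$.
For $\xi \in E$ the function $(G - \overline{G})(\xi,\xi)$ is non-positive on $B_{8s}$, so (\ref{eq:weakHarnack}) and polarization give
\[ \fint_{B_{4s}} |G - \overline{G}| \leq C \eps', \qquad \eps' := (N^{-1} + c_1) \eps. \]
Now apply (\ref{eq:meanvalue}) to $(G - \overline{G})(\xi,\xi)$ for all unit vectors $\xi$.
We get $G \leq \widehat{G} := \overline{G} + C \eps' I$ on $B_{2s}$.
If $\eps_1$ is small, then $A := \widehat{G}^{-1/2}$ satisfies $\|A\| \leq 2$.
The Gram matrix of $Au$ is $AGA$, and $I - AGA = A (\widehat{G} - G) A$.
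So $Au$ is a $C\eps'$-splitting on $B_s$.
It remains to choose first $N$ and then $c_1$ such that $C\eps' \leq \eps$.
\end{proof}

We can now prove a version of the slicing theorem of \cite{CN15}.
The covering argument in its proof is taken from there.

\begin{Proposition} \label{Prop:slice}
Given $v, \eps > 0$ and $0 < b \leq 1$, one can find $\delta_2 = \delta_2(v,\eps,b) > 0$ with the following property:

Suppose that $\kappa(1) \leq \delta_2$ and $|B(o,1)| \geq v$, and let $u : B(o,8) \to \IR^{n-2}$ be a $\delta_2$-splitting.
Then there is a point $x_0 \in B(o,b)$ such that
\begin{equation} \label{eq:goodslice}
 \parbox{0.8\textwidth}{for all $x \in B(x_0,1)$ with $u(x) = u(x_0)$ and all $0 < s \leq 1$, there is an $A \in GL(n-2)$ such that $Au$ is an $\eps$-splitting on $B(x,s)$.}
\end{equation}
\end{Proposition}

\begin{proof}
Write $k := n-2$.
In this proof the constants $C', c'$ may depend on $v, \eps, b$, but not on $\delta_2$.

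We first bound $\mu_u$.
Since $\nabla^* \nabla du^a = - \Ric(\nabla u^a, \cdot)$ and $G \leq I$, the measure
\[ \nu := \Delta J + C \big( |\nabla^2 u|^2 + |{\Ric}| \big) \]
is non-negative, and hence $\mu_u \leq \nu$.
Let $\chi$ be a cutoff function for $B(o,6)$.
By (\ref{eq:Bochner}) and (\ref{eq:Morrey}),
\[ 2 \int \chi |\nabla^2 u|^2 \leq \int \tr (G - I) \Delta \chi + C \int \chi |{\Ric}| \leq C \delta_2. \]
Also $\int \chi \Delta J = \int (J-1) \Delta \chi \leq C \delta_2$.
Therefore
\begin{equation} \label{eq:totalmass}
 \mu_u (B(o,3)) + \int_{B(o,3)} |\nabla^2 u|^2 \leq C \delta_2.
\end{equation}

Fix $\eps_* \in (0, \eps_1]$ so small that an $\eps_*$-splitting on $B(x,r)$, $r \leq 1$, is an $\eps$-splitting on $B(x,s)$ for all $s \in [\theta_1 r, r]$.
If $\delta_2$ is small, then $\kappa(1) \leq c_1 \eps_*$, and $u$ is an $\eps_*$-splitting on $B(x,1)$ for every $x \in B(o,2)$.
Starting from this ball, apply Lemma \ref{Lem:step} with $\eps_*$ repeatedly, for as long as the current map satisfies (\ref{eq:musmall}).
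If the process never stops, then $x$ has the property required in (\ref{eq:goodslice}).
Let $F \subset B(o,2)$ be the set of points at which it stops.

For $x \in F$ we obtain $r_x \leq 1$ and $A_x \in GL(k)$ with
\[ r_x^2 \, |{\det A_x}| \, \mu_u(B(x,r_x)) > c_1 \eps_* |B(x,r_x)| \geq c' r_x^n, \]
where we used (\ref{eq:Ahlfors}).
The differential of $A_x u$ has norm at most $2$ on $B(x,5r_x)$.
Indeed, either $r_x = 1$ and $A_x = I$, or the preceding map was a splitting on a ball of radius at least $8r_x$.
Since $k = n-2$, it follows that
\[ |u(B(x,5r_x))| \leq C r_x^{n-2} |{\det A_x}|^{-1} \leq C' \mu_u(B(x,r_x)). \]
By Vitali's covering lemma and (\ref{eq:totalmass}), the set $u(F)$ has outer measure at most $C' \delta_2$.

It now suffices to show that $|u(B(o,b))| \geq c'$, because for small $\delta_2$ we can then pick $x_0 \in B(o,b)$ with $u(x_0) \notin u(F)$.
Let $0 \leq \zeta \leq 1$ be a $4b^{-1}$-Lipschitz function with compact support in $B(o,b)$ that equals $1$ on $B(o,b/2)$.
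Let $\beta \geq 0$ be a fixed smooth function with compact support in the positive definite matrices that equals $1$ near $I$.
For small $\delta_2$ the measure $\sigma := u_* (\zeta \beta(G) \, dg)$ on $\IR^k$ has mass at least $c'$.
Write $(G_{ab}) := G^{-1}$.
For $\varphi \in C^\infty_c(\IR^k)$ we have $(\partial_a \varphi) \circ u = \sum_b G_{ab} \langle \nabla (\varphi \circ u), \nabla u^b \rangle$.
Integrating by parts and using (\ref{eq:totalmass}), we get
\[ \bigg| \int \partial_a \varphi \, d\sigma \bigg| = \bigg| \sum_b \int (\varphi \circ u) \big\langle \nabla \big( \zeta \beta(G) G_{ab} \big), \nabla u^b \big\rangle \bigg| \leq C' \sup |\varphi|. \]
So $\sigma$ has a density of bounded variation, whose $L^{k/(k-1)}$-norm is at most $C'$ by the Sobolev inequality.
By H\"older's inequality its support has measure at least $c'$, and this support lies in $u(B(o,b))$.
\end{proof}

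\section{Convergence on the regular part} \label{sec:regular}
We begin with a modulus of continuity for the metric, and for gradients of harmonic functions, in harmonic coordinates.

\begin{Lemma} \label{Lem:osc}
There is a dimensional constant $C_3$ such that the following is true for all sufficiently small $\eta$:

Let $\kappa(r^2) \leq \delta_0$, let $z : B(x,r) \to \IR^n$ be a harmonic embedding with $|G - I| \leq \eta$, and let $w$ be a harmonic function on $B(x,r)$ with $|\nabla w| \leq 1$.
Consider the vector-valued function $\Phi := (G^{ab}, \eta \langle \nabla w, \nabla z^a \rangle)$.
For $y \in B(x,r/2)$ let $\omega(s)$ be the diameter of $\Phi(B(y,s))$.
Then for $s \leq r/4$ and $\theta \leq 1/2$
\begin{equation} \label{eq:osc}
 \omega(\theta s) \leq C_3 \big( \theta \omega(s) + \omega(s)^2 + \kappa(s^2) \big), \qquad \int_{B(y,s/2)} |\nabla \Phi|^2 \leq C_3 s^{n-2}.
\end{equation}
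\end{Lemma}

\begin{proof}
Up to sign, the components of $\nabla^2 z$ are the Christoffel symbols, so $|\nabla^2 z| \leq C |\nabla G|$.
Differentiating $\langle \nabla w, \nabla z^a \rangle$ then shows that $\eta |\nabla^2 w| \leq C |\nabla \Phi|$.
So Bochner's formula gives
\[ |\Delta \Phi| \leq C_* \big( |\nabla \Phi|^2 + |{\Ric}| \big), \]
where $C_*$ does not depend on $\eta$.
Let $\Psi := |\Phi - \Phi(y)|^2$.
Since $\omega \leq C\eta$, we have for small $\eta$
\[ \Delta \Psi \geq |\nabla \Phi|^2 - |{\Ric}| \qquad \text{on } B(y,s). \]
Testing with a cutoff function and using (\ref{eq:Morrey}) proves the second bound.

Let $\GG$ be the Green operator of $B(y,s)$, and let $\Phi_0$ be the harmonic function on this ball with the boundary values of $\Phi$.
For every unit vector $e$, the function
\[ \langle e, \Phi - \Phi_0 \rangle + C_* \big( \Psi - 2 \GG |{\Ric}| \big) \]
is subharmonic with boundary values at most $C_* \omega(s)^2$.
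Hence $|\Phi - \Phi_0| \leq C \omega(s)^2 + C \kappa(s^2)$ by Lemma \ref{Lem:elliptic}.
By the gradient estimate, the oscillation of $\Phi_0$ on $B(y,\theta s)$ is at most $C \theta \omega(s)$.
This proves the first bound.
\end{proof}

We now fix $\eta \leq \frac1{100}$ such that Lemma \ref{Lem:osc} holds and such that always $C_3 \omega \leq \frac14$.
For a dimensional $\theta$ we then have
\begin{equation} \label{eq:oscdecay}
 \omega(\theta s) \leq \tfrac12 \omega(s) + C_3 \kappa(s^2).
\end{equation}

\begin{Proposition} \label{Prop:regular}
Let $X$ be the limit of a Kato sequence.
Then $\RR$ is a $C^1$-manifold with a continuous metric $g_\infty$, which locally induces $d$ and $\mm$.
For every open $U \Subset \RR$ there are $C^1$-embeddings $\psi_i : U \to M_i$, converging to the identity, such that $\psi_i^* g_i \to g_\infty$ uniformly.
If harmonic functions $w_i$ converge locally uniformly to $w$, then $w_i \circ \psi_i \to w$ in $C^1_{\mathrm{loc}}$.

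For a null sequence, $(\RR, g_\infty)$ is smooth and Ricci flat.
\end{Proposition}

\begin{proof}
Near any point of $\RR$ we have harmonic charts $z_i$ of a uniform size.
By (\ref{eq:oscdecay}) their Gram matrices $G_i$ are locally equicontinuous.
By (\ref{eq:oscdecay}) and the gradient estimate, so are the partial derivatives $\partial_a w_i = \sum_b (G_i)_{ab} \langle \nabla w_i, \nabla z_i^b \rangle$ of uniformly bounded harmonic functions.
This applies in particular to the transition maps.
So, along a subsequence, the metric coefficients converge in $C^0$ and the transition maps converge in $C^1$.
Patching the charts with a partition of unity, as in \cite[Chapter 11]{Pet16}, gives the maps $\psi_i$.

Consider now a null sequence, and regard the $G_i$ as functions on a fixed small ball in $\IR^n$.
They converge uniformly to some $G_\infty$, and they are bounded in $W^{1,2}$ by (\ref{eq:osc}).
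Equation (\ref{eq:Bochner}) takes the form
\begin{equation} \label{eq:system}
 \Delta_{g_i} G_i^{ab} = \mathcal{Q}^{ab}(G_i, \partial G_i) + 2 \Ric_{g_i}^{ab},
\end{equation}
where $\mathcal{Q}$ is quadratic in $\partial G_i$.
The last term tends to zero in $L^1$ by (\ref{eq:Morrey}), so the right-hand side is bounded in $L^1$.
Testing with $\zeta (G_i - G_\infty)$, for a cutoff function $\zeta$, shows that $G_i \to G_\infty$ strongly in $W^{1,2}_{\mathrm{loc}}$.
So $G_\infty$ is a continuous $W^{1,2}$-solution of $\Delta_{g_\infty} G_\infty = \mathcal{Q}(G_\infty, \partial G_\infty)$.
Continuous weak solutions of such elliptic systems with quadratic growth are smooth \cite[Chapter VI]{Gia83}.
The coordinates are harmonic for $g_\infty$, so (\ref{eq:system}) holds for $g_\infty$ as well, and we conclude that $\Ric_{g_\infty} = 0$.
\end{proof}

Next we prove an $\eps$-regularity statement, using Anderson's blow-up argument \cite{And90} with entropy in place of volume.

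\begin{Proposition} \label{Prop:epsreg}
If a null sequence converges to $\IR^n$ with the Lebesgue measure, then $\rho_\infty \equiv \infty$.
\end{Proposition}

\begin{proof}
Assume first that $\Sing = \emptyset$.
By \ref{it:harmonic}, on any given ball the identity of $\IR^n$ is a limit of harmonic maps $z_i$.
By Proposition \ref{Prop:regular} the maps $z_i \circ \psi_i$ converge to the identity in $C^1_{\mathrm{loc}}$.
So on the ball of half the radius the $z_i$ are eventually embeddings, and their Gram matrices tend to $I$ uniformly.
Hence $\rho_\infty \equiv \infty$.

It remains to rule out that $\rho(x_i) \to 0$ for a convergent sequence of points $x_i$.
Let $y_i \in B(x_i,1)$ minimize $\rho / (1 - d(x_i, \cdot))$, and set $r_i := \rho(y_i)$ and $e_i := 1 - d(x_i,y_i)$.
Then $r_i / e_i \to 0$, and $\rho \geq r_i/2$ on $B(y_i, e_i/2)$.
By Proposition \ref{Prop:regular}, the null sequence $(M_i, r_i^{-2} g_i, y_i)$ converges to a complete Ricci flat manifold $(Z,y)$ with its Riemannian measure.
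The entropy of $\IR^n$ vanishes, so $\NN_{y_i}(1) \to 0$ with respect to $g_i$.
By (\ref{eq:almostmono}) it follows that $\NN_{y_i}(r_i^2 t) \to 0$ for every $t > 0$.
So $\NN_y \equiv 0$ on $Z$, and Ni's rigidity theorem \cite{Ni04} shows that $Z = \IR^n$.
The first part of the proof now contradicts $\rho_\infty(y) = 1$.
\end{proof}

\section{Proof of Theorem \ref{Thm:main}}
We start by bounding the harmonic radius on the level sets found in Proposition \ref{Prop:slice}.

\begin{Lemma} \label{Lem:goodregular}
Given $v > 0$, one can find $\eps_4 = \eps_4(v) > 0$ and $b_4 = b_4(v) \in (0,1]$ with the following property:

Suppose that $\kappa(1) \leq \eps_4$ and $|B(x_0,1)| \geq v$, and let $u : B(x_0,2) \to \IR^{n-2}$ be a harmonic map that satisfies (\ref{eq:goodslice}) with $\eps = \eps_4$.
Then $\rho(x_0) \geq 2b_4$.
\end{Lemma}

\begin{proof}
Otherwise there are counterexamples $(M_i, g_i, x_i, u_i)$ with $\eps_i \to 0$ and $\rho(x_i) \to 0$.
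Let $y_i$ minimize $\rho / (1 - d(x_i,\cdot))$ on
\[ \Sigma_i := \{ x \in B(x_i,1) \; : \; u_i(x) = u_i(x_i) \}, \]
and rescale so that $\rho(y_i) = 1$.
This gives a null sequence based at $y_i$.
As in the previous proof, there are $L_i \to \infty$ such that $B(y_i,L_i)$ lies in the original unit ball and $\rho \geq \frac12$ on $\Sigma_i \cap B(y_i,L_i)$.
After decreasing $L_i$ we may assume that $\eps_i L_i^n \to 0$.

By (\ref{eq:goodslice}) there are invertible matrices $A_i$ such that $u_i' := A_i (u_i - u_i(y_i))$ is an $\eps_i$-splitting on $B(y_i,L_i)$.
Its zero set is $\Sigma_i \cap B(y_i,L_i)$, and its Gram matrix satisfies $\int |G - I| \leq C \eps_i L_i^n \to 0$.
By \ref{it:harmonic} and \ref{it:split}, the limit space is a product $\IR^{n-2} \times Y$ and the $u_i'$ converge to the projection $\pi$.

On $\RR$ the map $\pi$ is a submersion and the convergence $u'_i \to \pi$ is in $C^1_{\mathrm{loc}}$.
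By the implicit function theorem, every point of $\pi^{-1}(0) \cap \RR$ is a limit of points of $\Sigma_i$.
So on the connected set $\pi^{-1}(0)$, the continuous function $\rho_\infty$ omits all values in $(0,\frac12)$, and it equals $1$ at the base point.
Hence $\pi^{-1}(0) \subset \RR$.

By Proposition \ref{Prop:regular}, it follows that $Y$ is a smooth complete flat surface, equipped with its area measure.
It has quadratic area growth, so $Y = \IR^2$.
Now Proposition \ref{Prop:epsreg} contradicts $\rho(y_i) = 1$.
\end{proof}

\begin{Proposition} \label{Prop:codim4}
Let $X$ be the limit of a null sequence.
Then no tangent cone at a point of $\Sing$ splits off $\IR^{n-3}$.
In particular, $\Sing$ has Hausdorff dimension at most $n-4$, and it is empty if $n = 3$.
\end{Proposition}

\begin{proof}
We first show that $\Sing = \emptyset$ if $X = \IR^{n-2} \times Y$.
Let $y_i \to y \in X$.
By \ref{it:harmonic}, the projection to $\IR^{n-2}$ is a limit of harmonic maps $u_i$ on $B(y_i,32)$ with $\int_{B(y_i,16)} |G - I| \to 0$.
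By the gradient estimate, (\ref{eq:Bochner}) and (\ref{eq:meanvalue}), we have $G \leq (1+o(1)) I$ on $B(y_i,8)$.
So after multiplication by constants that tend to $1$, the $u_i$ are $o(1)$-splittings on $B(y_i,8)$.
The unit balls centered in $B(y_i,1)$ have volume at least some $v > 0$.
For large $i$, Proposition \ref{Prop:slice} and Lemma \ref{Lem:goodregular} give a point of $B(y_i, b_4(v))$ at which $\rho \geq 2b_4(v)$.
So $\rho(y_i) \geq b_4(v)$, and $y \in \RR$.

Now let $X$ be arbitrary and let $x \in \Sing$.
By a diagonal argument, every tangent cone $X'$ at $x$ is the limit of a null sequence $(M_i', g'_i, x'_i)$ with $\rho(x'_i) \to 0$.
So $X'$ does not split off $\IR^{n-2}$.
Note that we have proved this for all null sequences.

Suppose that $X' = \IR^{n-3} \times C(Y)$.
At points away from the axis $\IR^{n-3} \times \{ \text{vertex} \}$, the tangent cones of $X'$ split off $\IR^{n-2}$.
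So these points are regular for the sequence $M'_i$.
Thus $C(Y)$ is smooth and Ricci flat away from its vertex, and $Y$ is a closed surface of curvature $1$.
Since $C(Y)$ contains no line, $Y$ is connected and is not the sphere.
So $Y = \IR P^2$.

Let $\pi : X' \to \IR^{n-3}$ be the projection, let $h$ be the distance to the axis, and let $Y_0 := \{ \pi = 0, \, h = 1 \}$.
Choose smooth maps $(\pi_i, h_i)$ on $B(x'_i,10)$ that converge uniformly to $(\pi,h)$.
Using a partition of unity, we can arrange that $(\pi_i,h_i) \circ \psi_i \to (\pi,h)$ in $C^1$ near $Y_0$.
Let $a_i \to 0$ be regular values of $\pi_i$.
For large $i$ the set $\{ \pi_i = a_i, \, h_i \leq 1 \} \subset B(x_i',2)$ is a compact $3$-manifold whose boundary is diffeomorphic to $Y_0$.
This is impossible, because $\IR P^2$ has odd Euler characteristic.

The last assertion follows from \ref{it:cones}.
\end{proof}

By compactness we can turn this into a statement about a single manifold.

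\begin{Lemma} \label{Lem:cover}
Given $v > 0$ and $0 < q < 4$, one can find $\delta_5 = \delta_5(v,q) \in (0,\delta_0]$ with the following property:

Suppose that $\kappa(1) \leq \delta_5$ and that $|B(x,s)| \geq v s^n$ for all $s \leq \delta_5^{-1}$.
Then $\{ \rho \leq \delta_5 \} \cap B(x,1)$ is covered by finitely many balls of radii $s_j \leq \frac12$ with $\sum_j s_j^{n-q} \leq 1$.
If $n = 3$, then this set is empty.
\end{Lemma}

\begin{proof}
Counterexamples for $\delta_5 = 1/i$ would form a null sequence, with some limit $(X,x)$.
The sets $\{ \rho \leq 1/i \} \cap B(x_i,1)$ accumulate only on the compact set $\Sing \cap \overline{B(x,1)}$.
By Proposition \ref{Prop:codim4}, this set is empty if $n = 3$, and it has vanishing $\mathcal{H}^{n-q}$-measure if $n \geq 4$.
So it is covered by finitely many open balls as in the statement.
For large $i$, the corresponding balls in $M_i$ give a contradiction.
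\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Assume that $\delta \leq \delta_0$.
By doubling and (\ref{eq:Ahlfors}), there is a $v' = v'(v) > 0$ such that $|B(x,s)| \geq v' s^n$ for all $x \in B(o,2)$ and $s \leq 1$.
Set $\delta := \delta_5(v',q)$.
Then Lemma \ref{Lem:cover} applies, after rescaling, to every ball $B(x,s)$ with $s \leq \delta$ that meets $B(o,1)$.
If $n = 3$, then we get $\rho > \delta^2$ on $B(o,1)$, which proves the theorem.

Let $n \geq 4$ and $E := \{ \rho < r \} \cap B(o,1)$.
Cover $E$ by a bounded number of balls of radius $\delta$, so that their radii satisfy $\sum_j s_j^{n-q} \leq C(v,q)$.
If a ball in the cover has radius $s \geq r/\delta$, then $\rho \leq \delta s$ on $E$, and we replace this ball by the balls from Lemma \ref{Lem:cover}.
Balls that miss $E$ are always discarded.
Each replacement at least halves the radius and does not increase $\sum_j s_j^{n-q}$.
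So after finitely many steps all radii are less than $r/\delta$.
By (\ref{eq:Ahlfors}),
\[ |E| \leq C \sum_j s_j^n \leq C (r/\delta)^q \sum_j s_j^{n-q} \leq C(v,q) r^q. \qedhere \]
\end{proof}

\section{Proofs of Corollaries \ref{Cor:limits} and \ref{Cor:Q}}

\begin{proof}[Proof of Corollary \ref{Cor:limits}]
The limit and the sets $\RR$, $\Sing$ were introduced in Section \ref{sec:volume}, and $\RR$ is described by Proposition \ref{Prop:regular}.
Fix $D < \infty$, and choose $r_0 \leq 1$ with $f(r_0^2) \leq \delta_0$.
By doubling and (\ref{eq:Ahlfors}), there is a $v > 0$ such that $|B(x,s)| \geq v s^n$ for all $i$, all $x \in B(o_i, D+2)$ and all $s \leq r_0$.
Given $q < 4$, apply Theorem \ref{Thm:main} at a scale $s \leq r_0$ with $f(s^2) \leq \delta(n,v,q)$.
If $n = 3$, then this gives $\Sing \cap B(o,D) = \emptyset$.
In general it gives
\[ \mm \big( \{ \rho_\infty < r \} \cap B(o,D+1) \big) \leq C' r^q \]
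with $C'$ independent of $r$.
Since $\rho_\infty < r$ on the $r$-neighborhood of $\Sing$, the number of disjoint $r$-balls centered in $\Sing \cap B(o,D)$ is $O(r^{q-n})$.
This proves the dimension bound.

Suppose finally that $f(t) = O(t^{\alpha/2})$, and choose $\theta \leq \frac12$ with $2 C_3 \theta \leq \frac12 \theta^\alpha$.
By (\ref{eq:oscdecay}) we have $\omega(s) \leq \theta$ below a uniform scale.
From then on (\ref{eq:osc}) reads $\omega(\theta s) \leq \frac12 \theta^\alpha \omega(s) + O(s^\alpha)$, and iteration gives $\omega(s) = O(s^\alpha)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Q}]
In this proof the constants may depend on $\Lambda$, $p$ and $\alpha$.
Define $a > 0$ by $\alpha = 1 - \frac{n(1+a)}{2p}$, and let $S := R + \Lambda + 1 \geq 1$.
The lower bound on $Q$ gives $\Delta S \leq - c |{\Ric}|^2 + C S^2$.
Hence
\[ \Delta S^{-a} \geq - a S^{-1-a} \Delta S \geq c S^{-1-a} |{\Ric}|^2 - C S^{1+a}. \]
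Since $\int_0^t P_s \Delta S^{-a} \, ds = P_t S^{-a} - S^{-a} \leq 1$, we obtain
\begin{equation} \label{eq:weightedRic}
 \int_0^t P_s \big( S^{-1-a} |{\Ric}|^2 \big) ds \leq C + C \int_0^t P_s S^{1+a} \, ds.
\end{equation}

Let $T \in (0,1]$ be maximal with $\kappa(T) \leq \delta_0$, and let $s \leq T$.
The integral of $S^p$ over any ball of radius $\sqrt{s}$ is at most $C$.
Summing the Gaussian upper bound over a maximal $\sqrt{s}$-separated set, we get $P_s S^p \leq C s^{-n/2}$.
So $P_s S^{1+a} \leq C s^{\alpha - 1}$ by Jensen's inequality.
As in \cite[Lemma 3.3]{BZ19}, we now apply the Cauchy--Schwarz inequality with respect to the heat kernel.
Together with (\ref{eq:weightedRic}), it yields for $t \leq T$
\[ \int_0^t P_s |{\Ric}| \, ds \leq \bigg( \int_0^t P_s \big( S^{-1-a} |{\Ric}|^2 \big) ds \bigg)^{1/2} \bigg( \int_0^t P_s S^{1+a} \, ds \bigg)^{1/2} \leq C t^{\alpha/2}. \]
If $T < 1$, then $\delta_0 = \kappa(T) \leq C T^{\alpha/2}$.
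So $T \geq c$ in any case, and the bound extends to all $t \leq 1$ by subadditivity.
\end{proof}

\section{Proof of Corollary \ref{Cor:finite}}
For $n = 3$ the corollary follows directly from Corollary \ref{Cor:limits}, so let $n = 4$.
We use a bubble decomposition in the spirit of \cite{AC91} and \cite{CN15}, in which the scales are selected by the entropy.

\begin{Lemma} \label{Lem:orders}
Let $X$ be the limit of a Kato sequence of $4$-manifolds.
Then $N(x) := \lim_{t \to 0} e^{-\NN_x(t)}$ is a positive integer for every $x \in X$.
The set $\Sing$ is discrete, and $N \geq 2$ on $\Sing$.

For a null sequence, $N_\infty := \lim_{t \to \infty} e^{-\NN_x(t)}$ is also an integer.
It does not depend on $x$, and $N(x) \leq N_\infty$.
If equality holds, then $X$ is a flat cone $\IR^4/\Gamma$ with vertex $x$, and $\Sing \subset \{x\}$.
\end{Lemma}

\begin{proof}
Suppose first that the limit of a null sequence is a metric cone.
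By Proposition \ref{Prop:codim4}, all points other than the vertex are regular.
So the link is an Einstein $3$-manifold, and the cone is $\IR^4/\Gamma$ with its Riemannian measure, where $\Gamma$ acts freely on $S^3$.
At the vertex, the volume density and $e^{\NN}$ both equal $|\Gamma|^{-1}$.
If the vertex is singular, then $|\Gamma| \geq 2$ by Proposition \ref{Prop:epsreg}.

By a diagonal argument, this applies to the tangent cones, at $x$ and at infinity, of the limit of any null sequence.
So $N(x)^{-1}$ and $N_\infty^{-1}$ are the volume densities at $x$ and at infinity.
The assertions about $N_\infty$ follow from the Bishop--Gromov inequality and \ref{it:cones}.

For a Kato sequence, $N(x)$ exists by (\ref{eq:almostmono}).
Every tangent cone at $x$ is the limit of a null sequence and has constant entropy at its base point.
So it is a flat cone with $|\Gamma| = N(x)$.
If $x \in \Sing$, then the null sequence can be chosen such that the vertex is singular, so $N(x) \geq 2$.
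If singular points $x_j \neq x$ converged to $x$, then rescaling by $d(x,x_j)$ would produce such a cone with a singular point other than the vertex.
\end{proof}

We will use that spherical space forms of dimension three have finite mapping class groups \cite{McC02}.
So gluing finitely many fixed compact manifolds along such boundary components yields only finitely many diffeomorphism types.

\begin{Lemma} \label{Lem:bubble}
Let $X$ be the limit of a Kato sequence of $4$-manifolds, and let $x \in \Sing$.
Then $x$ has arbitrarily small compact neighborhoods $U$ with the following property:

The boundary $\partial U \subset \RR$ is a $C^1$-hypersurface diffeomorphic to a spherical space form.
Along a subsequence there are mutually diffeomorphic compact domains $U_i \subset M_i$ that converge to $U$, and $\psi_i^{-1}(\partial U_i) \to \partial U$ in $C^1$.
\end{Lemma}

\begin{proof}
We argue by induction on $N := N(x)$.
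Fix a small $r > 0$ such that $x$ is the only singular point in $B(x,3r)$.
Let $x_i \in M_i$ minimize $\rho$ on closed balls that converge to $\overline{B(x,2r)}$.
Then $x_i \to x$.

Set $\ell := -\log (N - \frac12)$, so that $-\log N < \ell < 0$.
For a small fixed $\tau > 0$, let
\[ t_i := \sup \{ t \leq \tau \; : \; \NN_{x_i}(t) \geq \ell \} > 0. \]
By (\ref{eq:almostmono}) and the convergence of the entropy, we have $t_i \to 0$, and hence $\NN_{x_i}(t_i) = \ell$ for large $i$.
For the same reasons, $\liminf_i \NN_{x_i}(t_i') \geq - \log N$ for every sequence $t'_i \to 0$.

Let $(Z,z)$ be the limit of $(M_i, t_i^{-1} g_i, x_i)$.
On $Z$ we have $N - \frac12 \leq e^{-\NN_z(t)} \leq N$ for $t \geq 1$, so $N_\infty = N$.
We claim that $N(z') < N$ for every singular point $z' \in Z$.
Otherwise $Z$ is a flat cone whose only singular point is its vertex $z'$.
The choice of $x_i$ gives $\rho_\infty(z) \leq \rho_\infty(z') = 0$, so $z = z'$.
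But then $\NN_z(1) = -\log N \neq \ell$, which is a contradiction.

Next we look at the intermediate scales.
Suppose that $s_i \to 0$ and $s_i^2 / t_i \to \infty$, possibly along a subsequence.
At the base point of the limit of $(M_i, s_i^{-2} g_i, x_i)$, we have $N - \frac12 \leq e^{-\NN} \leq N$ at all times.
By Lemma \ref{Lem:orders}, this limit is a flat cone that is regular away from the base point.

Let $h_i$ be the Dirichlet Green function of $B(x_i,r)$ with pole $x_i$.
By the maximum principle and Lemma \ref{Lem:elliptic}, it differs from $\int_0^{r^2} K(x_i,\cdot,t) \, dt$ by a uniformly bounded function.
So near $x_i$ it is uniformly comparable to $d(x_i,\cdot)^{-2}$.
Hence, away from the vertex of the cone, the functions $s_i^2 h_i$ subconverge in $C^1_{\mathrm{loc}}$ to a harmonic function that is comparable to $|y|^{-2}$.
Such a function is a constant multiple of $|y|^{-2}$.
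As the $s_i$ were arbitrary, there is a $c' > 0$ such that for all large $\lambda$, and then all large $i$,
\[ |\nabla h_i| \geq c' h_i^{3/2} \qquad \text{on } \{ \lambda \leq h_i \leq (\lambda t_i)^{-1} \}, \]
and such that the level sets of $h_i$ in this range are diffeomorphic to spherical space forms.
In particular, $U_i := \{ h_i \geq \lambda \}$ is diffeomorphic to $U_i' := \{ t_i h_i \geq \lambda^{-1} \}$.

Pass to a subsequence such that $h_i$ converges on $B(x,r) \setminus \{x\}$ and $t_i h_i$ converges on $Z \setminus \{z\}$.
Choose $\lambda$ such that the two limiting level sets avoid the discrete singular sets.
Then $U_i$ and the rescaled $U_i'$ converge to compact domains $U \subset X$ and $U' \subset Z$, and their boundaries converge in $C^1$.
The domain $U'$ contains finitely many singular points, and none if $N = 2$.
Apply the induction hypothesis at each of them, and Proposition \ref{Prop:regular} on the rest of $U'$.
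This shows that, along a subsequence, the $U'_i$ are glued from the same pieces along spherical space forms.
So infinitely many of them are diffeomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:finite}]
Suppose that there is a sequence of pairwise non-diffeomorphic $4$-manifolds $M_i$ that satisfy the assumptions.
By doubling it is a Kato sequence, and it subconverges to a compact space $X$ with finitely many singular points.
Remove from $M_i$ the domains given by Lemma \ref{Lem:bubble}, one for each singular point.
By Proposition \ref{Prop:regular}, the remaining manifolds are diffeomorphic to each other for large $i$.
So along a subsequence the $M_i$ are glued from the same pieces along spherical space forms, and infinitely many of them are diffeomorphic.
This is a contradiction.
\end{proof}

\end{document}
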